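\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\proj}{\mathbf{P}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bS}{\mathsf{S}}
\newcommand{\bN}{\mathsf{N}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rarr}{\rightarrow}

\begin{document}

\title{Gromov-Witten theory and divisorial contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}

The Gromov-Witten invariants of a nonsingular, projective variety $Y$
depend only upon the symplectic deformation type of $Y$. The minimal
model program for $Y$ is governed by rational curves of positive
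anticanonical degree. We compare the two theories in codimension 1.

In \cite{MNOP2}, the GW/DT correspondence was extended from the
Calabi-Yau case to curve classes of positive anticanonical degree.
Forms of the correspondence are now known for many 3-folds
\cite{MR,PP,Par}. However, the correspondence does not predict which
insertions have nonzero invariants. If $Y$ is not uniruled, the genus 0
invariants of nonzero degree with a point insertion vanish. The next
insertion is the class of a curve. For 3-folds, no other even primary
field lowers the virtual dimension.

The invariants with a curve insertion define a subspace
$\bS(Y)\subset H^2(Y,\Q)$, spanned by the divisors virtually swept out
by rational curves. The divisors contracted by the minimal model program
span a second subspace $\bN(Y)$. We expect the two to be equal.
The Gromov-Witten theory of extremal rays and uniruled divisors has been
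studied in \cite{LR,Ruan1}, and the relationship to the Kodaira dimension
of 3-folds in \cite{Wu}. The main difficulty is that divisors are
contracted on {\em singular} models, which may be reached only after many
flips. In dimension at least 4, the singularities are not classified.

We prove the inclusion $\bS(Y)\subset\bN(Y)$ for all non-uniruled $Y$.
Our main result is a nonvanishing theorem in the opposite direction.
In every dimension, a plt divisorial contraction of a variety with
arbitrary $\Q$-factorial terminal singularities is detected by a
descendent invariant of a resolution. The equality $\bS(Y)=\bN(Y)$
follows whenever the divisorial steps of the program are plt. No
condition is placed on the flips. If such a variety is birational to a
terminal Calabi-Yau variety, then so is every projective manifold of the
same symplectic deformation type.

The results fall short of a full comparison. We have not been able to
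remove the plt hypothesis, and we do not prove the symplectic invariance
of the Kodaira dimension in general. No new case of the GW/DT
correspondence is claimed. The obstacle is described in
Section~\ref{last}.

\subsection{Acknowledgments}

Free rational curves in the nonsingular locus of a klt Fano variety are
provided by a theorem of Z.~Xu \cite{Xu}, see also \cite{CT}. The idea of
regluing a neighborhood of a curve to remove obstructions is taken from
Pardon \cite{Par}. The control of an equivariant virtual class by a
proper map to a representation follows Lemma 2 of \cite{MNOP2} and
Givental's study of graph spaces \cite{Giv}. Dimension bounds which
ignore attached trees appear for point descendents in \cite{PD}. Positive
discrepancies are used to control holomorphic curves in \cite{Atoms,McL},
and a vanishing related to Theorem~\ref{van} can be found in
\cite{Atoms}. The induction of Section~\ref{degen} is that of
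\cite{HLR,MP}, with a curve class in place of the point class.

\section{Divisors swept out by rational curves}

\subsection{GW theory}

Let $Y$ be a nonsingular, complex, projective variety of dimension
$n\geq 2$. All cohomology classes will be rational and of even degree.
Let $\beta$ be a nonzero curve class, and let
$$c=-K_Y\cdot\beta .$$
Let $\Sigma_\beta\subset Y$ denote the image of the evaluation map of
$\overline M_{0,1}(Y,\beta)$.

We label the markings of $\overline M_{0,1+r}(Y,\beta)$ by $0,\ldots,r$.
Consider a product of descendent fields,
$$\xi=\prod_{i=1}^r\psi_i^{k_i}\,\ev_i^*(\alpha_i),\qquad
\alpha_i\in H^{2l_i}(Y),\quad l_i\geq 1,$$
and an integer $k\geq 0$ satisfying
\begin{equation}\label{dimc}
k+\sum_{i=1}^r(k_i+l_i-1)=c-1 .
\end{equation}
The push-forward
\begin{equation}\label{sweep}
\ev_{0*}\Big(\psi_0^k\,\xi\cap[\overline M_{0,1+r}(Y,\beta)]^{vir}\Big)
\in H_{2n-2}(\Sigma_\beta)
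\end{equation}
determines a class in $H^2(Y)$. Its pairing with
$\gamma\in H^{2n-2}(Y)$ is the genus 0 invariant
$$\Big\langle\tau_k(\gamma)\prod_{i=1}^r\tau_{k_i}(\alpha_i)
\Big\rangle_\beta .$$
If $\Sigma_\beta\neq Y$, then \eqref{sweep} is a linear combination of
the divisorial components of $\Sigma_\beta$.

Let $\bS(Y)\subset H^2(Y)$ be the span of all the classes \eqref{sweep}.
Two nonsingular, projective varieties are {\em symplectic deformation
equivalent} if, after identification by a diffeomorphism, their K\"ahler
forms are joined by a path of symplectic forms. The identification
preserves $K_Y$ and the genus 0 theory \cite{Sie}, and hence $\bS(Y)$.

\subsection{Mori theory}

We follow the terminology of \cite{KM}. By \cite{BDPP}, $Y$ is not
uniruled if and only if $K_Y$ is pseudo-effective. Assume $Y$ is not
uniruled, and let $A$ be an ample divisor.

A prime divisor of $Y$ is {\em negative} if it lies in the stable base
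locus of $K_Y+\epsilon A$ for some rational $\epsilon>0$. The negative
divisors are the components of the negative part of the divisorial
Zariski decomposition of $K_Y$. They are finite in number, and their
classes are linearly independent \cite[Chapter III]{Nak}. Let
$$\bN(Y)\subset H^2(Y)$$
be their span. The negative divisors of a blow-up of $Y$ along a
nonsingular center are the exceptional divisor and the strict transforms
of the negative divisors of $Y$.

By \cite{BCHM} applied to $K_Y+\epsilon A$ for small $\epsilon$, there is
a finite sequence of flips and divisorial contractions of $K$-negative
extremal rays,
\begin{equation}\label{mmp}
Y=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_N ,
\end{equation}
which contracts exactly the negative divisors. The varieties $X_i$ are
projective, $\Q$-factorial, and terminal.

Let $X$ be a projective, $\Q$-factorial, terminal variety, and let
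$$\phi:X\rarr X'$$
be a divisorial contraction of a $K_X$-negative extremal ray with
exceptional divisor $E$. We call $\phi$ a {\em plt contraction} if the
pair $(X,E)$ is purely log terminal near the general fiber of
$E\rarr\phi(E)$. Neither $K_X$ nor $E$ is required to be Cartier. The
blow-up of a nonsingular variety along a connected, nonsingular center of
codimension at least 2 is a plt contraction.

\subsection{The comparison}

\noindent{\bf Conjecture 1.} If $Y$ is not uniruled, then
$\bS(Y)=\bN(Y)$.
\vspace{10pt}

One inclusion requires no further hypothesis.

\begin{tm}\label{van}
If $Y$ is not uniruled, then $\bS(Y)\subset\bN(Y)$.
\end{tm}

For the opposite inclusion, nonzero invariants must be produced. Let
$\phi:X\rarr X'$ be a plt contraction. Let
$$\pi:Y\rarr X$$
be a projective log resolution of $(X,E)$ which is an isomorphism away
from the singular points of $X$ and $E$. Let $D$ be the strict transform
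of $E$, and let $F=\sum_jF_j$ be the reduced exceptional divisor of $\pi$.

\begin{tm}\label{nonvan}
There exist free rational curves $\proj^1\rarr D$ which are disjoint
from $F$ and contracted by $\phi\circ\pi$. Let $\beta$ be the class of
any such curve. Then $c=-K_Y\cdot\beta$ and $d=-D\cdot\beta$ are
positive, and
$$\ev_{0*}\Big(\psi_0^{c-1}\cap[\overline M_{0,1}(Y,\beta)]^{vir}\Big)
=m\,D+\sum_jm_jF_j\,,\qquad(-1)^{d-1}m>0 .$$
\end{tm}

\begin{tm}\label{equal}
Suppose $Y$ is not uniruled and some nonsingular, projective, birational
model of $Y$ admits a sequence \eqref{mmp} in which every divisorial
contraction is plt. Then
$$\bS(Y)=\bN(Y).$$
\end{tm}

In the following consequence, no assumption is made on the birational
geometry of $Y_2$.

\begin{cor}\label{kod}
Let $Y_1$ and $Y_2$ be symplectic deformation equivalent, and let $Y_1$
satisfy the hypothesis of Theorem \ref{equal}.
\begin{enumerate}
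\item[(i)] $Y_2$ is not uniruled and $\bN(Y_1)\subset\bN(Y_2)$. Equality
holds if $Y_2$ also satisfies the hypothesis.
\item[(ii)] If $Y_1$ is birational to a projective, terminal variety with
numerically trivial canonical class, then so is $Y_2$. In particular,
$Y_2$ has Kodaira dimension 0.
\end{enumerate}
\end{cor}

\subsection{An example}

Let $X=Y$ be nonsingular, and let $D\cong\proj^{n-1}$ have normal bundle
$\oh(-e)$ with $0<e<n$. Let $H$ be the hyperplane class, and let $\beta$
be $s$ times the class of a line. Then $d=es$ and $c=(n-e)s$. By the
mirror formula for concave bundles \cite{Giv2}, the 1-point descendents
in class $\beta$ are the coefficients of
$$\frac{D\,\prod_{j=1}^{es-1}(D-jz)}{\prod_{j=1}^{s}(H+jz)^n}.$$
Extracting the coefficient of $z^{-c-1}$, we find
$$m=(-1)^{es-1}\,\frac{(es-1)!}{(s!)^n},$$
in agreement with Theorem \ref{nonvan}. The factor $(-1)^{d-1}(d-1)!$
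will appear in the proof. The remaining factor will be the degree of an
effective cycle.

\section{Reglued sections}

\subsection{Summary}

The rational curves of Theorems \ref{van} and \ref{nonvan} lie in a
divisor and are typically obstructed. We will deform the fibration
$Y\times\proj^1\rarr\proj^1$ by regluing along an annulus. In the total
family, the sections are unobstructed. The vertical components remain
obstructed, but they will be forgotten by a proper map to a vector
space. The image of the virtual class is then determined by a dimension
count.

The following data are fixed in Sections \ref{mod}--\ref{loc}. Let
$\beta$ be a nonzero curve class with $\Sigma_\beta\neq Y$. Let $D$ be a
divisorial component of $\Sigma_\beta$, and let $p\in D$ be a nonsingular
point of $\Sigma_\beta$. Let $A$ be a very ample divisor, not containing
$p$, for which $T_Y(A)$ is globally generated, and let
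$$b=A\cdot\beta .$$
Let $V$ be a small polydisc centered at $p$, with closure disjoint from
$A$ and with coordinates $x=(x_1,\ldots,x_n)$ satisfying
$$\Sigma_\beta\cap V=\{x_1=0\}.$$
Finally, let $M\geq 2b$ be an integer.

\subsection{The moduli space}\label{mod}

Let $t$ be the coordinate on $\proj^1$. Let $U\cong\com^{nM}$ be the
space of polynomials
$$u(t)=\sum_{j=1}^Mu_jt^j,\qquad
u_j=(u_{1,j},\ldots,u_{n,j})\in\com^n .$$
Define $\cY_u$ by gluing the manifolds
$$\big(Y\times\{|t|<1\}\big)\cup\big(V\times\{|t|<3\}\big)
\qquad\text{and}\qquad\com^n\times\{2<|t|\leq\infty\}$$
along the open embedding
$$V\times\{2<|t|<3\}\ \ni\ (x,t)\ \longmapsto\ (x-u(t),t).$$
The graph of the embedding is closed in the product of the two pieces, so
$\cY_u$ is Hausdorff. We obtain a family of complex manifolds over $U$
with submersions $\cY_u\rarr\proj^1$.

A section of $\cY_u$ is a pair of holomorphic maps
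$$f:\{|t|<3\}\rarr Y,\qquad g:\{|t|>2\}\cup\{\infty\}\rarr\com^n,$$
where $f(t)\in V$ for $|t|\geq1$ and $x\circ f=u+g$ on the overlap. The
class $\beta'\in H_2(Y,\mathbb Z)$ of the section is defined by closing
the disc $f|_{|t|\leq 5/2}$ with a disc in $V$. By positivity of
intersections,
\begin{equation}\label{pos}
G\cdot\beta'\geq0\quad\text{for every effective divisor $G\subset Y$
disjoint from $V$,}
\end{equation}
with equality if and only if $f$ avoids $G$.

Let $\cM\rarr U$ be the moduli space of genus 0 stable maps to the
manifolds $\cY_u$, of degree 1 over $\proj^1$ and of total class $\beta$.
A point of $\cM$ consists of $u$, a section of class $\beta'$, and
vertical trees of nonzero effective classes $\beta_1,\ldots,\beta_l$ over
distinct points $t_1,\ldots,t_l$, with
$$\beta=\beta'+\beta_1+\cdots+\beta_l .$$
The fibers over $|t|\geq1$ contain no compact curves, so $|t_i|<1$. By
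\eqref{pos}, we have $0\leq A\cdot\beta'\leq b$ and $l\leq b$.

The space $\cM$ is a separated, complex analytic, Deligne-Mumford stack
with the usual perfect obstruction theory. The divisor $A$ and the map to
$\proj^1$ polarize the stable maps, so the obstruction theory has a global
resolution. The construction of \cite{BF} yields a virtual class in
Borel-Moore homology, as in the analytic setting of \cite{Par}, of
complex dimension
$$v=nM+n+c .$$
Rotation of $t$ defines an $S^1$-action on all these objects. From now
on, homology means $S^1$-equivariant Borel-Moore homology. Let $z$ be the
weight of the tangent line at $0\in\proj^1$. The direction $u_{i,j}$ in
$U$ has weight $-jz$.

If $u=0$, then $g$ takes values in $V$ by the maximum principle. Hence
the fiber of $\cM$ over $0\in U$ is an open set of the algebraic graph
space
$$\overline M_{0,0}\big(Y\times\proj^1,(\beta,1)\big),$$
and the Gysin pull-back $0^![\cM]^{vir}$ is the restriction of the usual
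virtual class.

\subsection{A proper map}

Expand $g=g_0+g_1t^{-1}+g_2t^{-2}+\cdots$. Intersection with $A$ defines
an effective divisor of degree $b$ in the unit disc,
$$f^*(A)+\sum_{i=1}^l(A\cdot\beta_i)\,t_i .$$
By the determinantal construction of \cite{KnM}, these divisors form a
relative Cartier divisor on $\cM\times\proj^1$. The power sums
$s_1,\ldots,s_b$ of the $b$ points are therefore holomorphic on $\cM$.
Let $L$ be the vector space with coordinates
$g_1,\ldots,g_M,s_1,\ldots,s_b$. All the weights of $L$ are
{\em positive} multiples of $z$. We obtain an equivariant map
$$\Phi=\big(u,\ g_0,\ (g_1,\ldots,g_M,s_1,\ldots,s_b)\big):
\ \cM\rarr U\times\com^n\times L .$$

Since $M\geq2b$, a map $\proj^1\rarr Y$ of degree at most $b$ is
determined by its $M$-jet at $\infty$. On $\Phi^{-1}(0)$, the section is
therefore constant, and there is a single tree lying over $t=0$. So
$$\Phi^{-1}(0)=\ev_0^{-1}(p)\subset\overline M_{0,1}(Y,\beta)$$
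is compact. We may then replace $\cM$ by an arbitrarily small invariant
neighborhood of $\Phi^{-1}(0)$ for which
$$\Phi:\cM\rarr U^\circ\times V^\circ\times L^\circ$$
is {\em proper}, where the factors are polydiscs about the origin. After
shrinking $V^\circ$, we may assume $\cM$ contains
$\ev_0^{-1}(V^\circ)\subset\overline M_{0,1}(Y,\beta)$. By Remmert's
theorem, $\Phi$ takes closed analytic sets to closed analytic sets.

A subset of the target will be said to have dimension at most $e$ if it
is covered by countably many holomorphic images of analytic spaces of
dimension at most $e$. Let $\cN\subset\cM$ be the open set of sections
without vertical trees.

\begin{lm}\label{count}
Let $\cM$ be sufficiently small.
\begin{enumerate}
\item[(i)] $\cN$ is unobstructed and nonsingular of dimension $v$.
\item[(ii)] Suppose all vertical trees lie in a Zariski closed set
$R\neq Y$. The image under $\Phi$ of the locus where the section has
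class $\beta'$ has dimension at most $nM+n-K_Y\cdot\beta'$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\cE$ be the pull-back of the vertical tangent bundle of $\cY_u$ to
the domain $C$. On $\Phi^{-1}(0)$, the bundle $\cE(A)$ is globally
generated, so
$$H^1(C,\cE(A))=0 .$$
By semicontinuity, we may assume the vanishing holds on $\cM$. It passes
to the restriction of $\cE(A)$ to the section $\proj^1\subset C$. Hence
every summand of $\cE|_{\proj^1}$ has degree at least $-b-1$. Since
$M\geq 2b$ and $l\leq b$,
\begin{equation}\label{hone}
H^1\big(\proj^1,\cE(M\cdot\infty-t_1-\cdots-t_l)\big)=0 .
\end{equation}

Consider deformations of the section together with $u$. The tangent space
to $U$ is the space of principal parts of order at most $M$ at $\infty$,
and the Kodaira-Spencer map to $H^1(\proj^1,\cE)$ is, up to sign, the
associated connecting homomorphism. The tangent and obstruction spaces
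are therefore
$$H^0(\proj^1,\cE(M\cdot\infty))\quad\text{and}\quad
H^1(\proj^1,\cE(M\cdot\infty))=0 .$$
The degree of $\cE|_{\proj^1}$ is $-K_Y\cdot\beta'$. So the sections
which occur lie in a manifold of dimension $nM+n-K_Y\cdot\beta'$, and (i)
follows.

The value of $\Phi$ depends only upon $u$, the section, the points $t_i$,
and the integers $A\cdot\beta_i$. The points contribute $l$ parameters.
By \eqref{hone}, evaluation of the section at $t_1,\ldots,t_l$ is a
submersion to $Y^l$. The conditions $f(t_i)\in R$ thus have codimension
at least $l$, and (ii) follows.
\end{proof}

\subsection{Localization}\label{loc}

Let $\xi$ and $k$ satisfy \eqref{dimc}. Let $\cM_r\rarr\cM$ be the
corresponding space of $r$-pointed stable maps. We denote the composition
with $\Phi$, which is proper, again by $\Phi$. Each class $\alpha_i$ has
positive degree, so it can be represented by a form vanishing near the
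closure of $V$. Extension by zero defines an equivariant class on the
family $\cY_u$. Hence $\xi$ is defined on $\cM_r$.

Let $D^\circ=D\cap V^\circ$. If $u=0$, the point $g_0$ lies on a genus 0
curve of class $\beta$. Therefore,
$$\Phi(\cM)\cap\{u=0\}\ \subset\ D^\circ\times L^\circ .$$
The homology of $D^\circ\times L^\circ$ is the free $\Q[z]$-module
generated by the fundamental class.

\begin{lm}\label{local}
Let $m$ be the coefficient of $D$ in \eqref{sweep}, and let $e(L)$ be the
product of the weights of $L$. Then
$$0^!\,\Phi_*\big(\xi\cap[\cM_r]^{vir}\big)
=m\ \frac{e(L)}{z^{k+2}}\ [D^\circ\times L^\circ].$$
\end{lm}

\begin{proof}
Gysin pull-back commutes with proper push-forward, so we may calculate on
the graph space. We restrict the virtual localization formula \cite{GP}
to our invariant open set. At a fixed point, the section is constant, the
class $\beta$ lies over $0$, and the markings lie over $0$ or $\infty$.
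Since $\alpha_i$ vanishes on $V$, the loci with a marking over $\infty$
do not contribute. The remaining locus is
$$\ev_0^{-1}(V^\circ)\subset\overline M_{0,1+r}(Y,\beta),$$
with virtual normal Euler class $z(z-\psi_0)$. It maps to
$D^\circ\times 0$ by $\ev_0$. The left side of the formula is thus the
product of $e(L)\,[L^\circ]$ with
$$\sum_{j\geq0}\frac{1}{z^{j+2}}\ \ev_{0*}\Big(\psi_0^j\,\xi\cap
[\overline M_{0,1+r}(Y,\beta)]^{vir}\Big)\Big|_{D^\circ}.$$
Since $D^\circ$ is a polydisc, only the term of complex dimension $n-1$
survives. This is the term $j=k$.
\end{proof}

\subsection{Proof of Theorem \ref{van}}

Let $D$ be a divisorial component of $\Sigma_\beta$ which is not
negative. We will show the coefficient $m$ of $D$ in \eqref{sweep}
vanishes.

Fix a rational number $0<\epsilon<1/b$. There is an effective
$\Q$-divisor $G$, numerically equivalent to $K_Y+\epsilon A$, whose
support does not contain $D$. Choose $p$ and $V$ away from $G$. By
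\eqref{pos}, the class of every section in $\cM$ satisfies
$$K_Y\cdot\beta'\geq-\epsilon\,A\cdot\beta'>-1 ,$$
so $K_Y\cdot\beta'\geq0$.

Since $Y$ is not uniruled, the rational curves of degree at most $b$ lie
in a closed set $R\neq Y$. By Lemma \ref{count}, the analytic set
$\Phi(\cM)$ has dimension at most $nM+n$. By \eqref{dimc}, the class
$\xi\cap[\cM_r]^{vir}$ has dimension $nM+n+k+1$. Its push-forward to
$\Phi(\cM)$ must vanish. By Lemma \ref{local}, $m=0$.
\qed

\subsection{Proof of Theorem \ref{nonvan}}

\subsubsection{Free curves}

Let $W$ be a general fiber of $E\rarr\phi(E)$. Terminal varieties are
nonsingular in codimension 2. By the plt condition and adjunction
\cite[Chapter 5]{KM}, the divisor $E$ is normal and klt near $W$, with
canonical class $(K_X+E)|_E$. Both $-K_X$ and $-E$ are $\phi$-ample.
Hence $W$ is a klt Fano variety of positive dimension. The singular loci
of $X$ and $E$ meet $W$ in codimension at least 2.

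By \cite[Theorem 1.1]{Xu}, every klt Fano variety of positive dimension
contains a free rational curve in its nonsingular locus. A general
deformation of a free curve avoids any given subset of codimension 2. We
obtain a free curve in $W$ which avoids the singularities of $X$ and $E$.
The normal bundle of $W$ in $E$ is trivial along the curve. So the curve
lifts to a free curve in $D$ disjoint from $F$.

Let $\beta$ be the class of any curve as in the statement. Then
$F_j\cdot\beta=0$ for all $j$, and $c$ and $d$ are positive by
$\phi$-ampleness. Since $\beta$ is contracted by $\phi\circ\pi$,
$$D\subset\Sigma_\beta\subset D\cup F .$$
Only the sign of $m$ remains to be determined.

\subsubsection{Discrepancies}

Over $X'$, the class $K_X$ is numerically equivalent to $aE$ for some
$a>0$. Write
\begin{eqnarray*}
K_Y&=&\pi^*K_X+\sum_ja_jF_j\,,\\
K_Y+D+F&=&\pi^*(K_X+E)+\sum_jb_jF_j\,.
\end{eqnarray*}
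Since $X$ is terminal, all $a_j$ are positive. A fiber of $\phi\circ\pi$
over a point of $\phi(E)$ is {\em good} if $b_j>0$ for every $F_j$
meeting the fiber. By the plt condition, the general fiber is good.

\begin{lm}\label{disc}
Let $\alpha$ be a nonzero, effective 1-cycle contracted by
$\phi\circ\pi$ with $F_j\cdot\alpha\leq0$ for all $j$.
\begin{enumerate}
\item[(i)] $K_Y\cdot\alpha\leq-1$.
\item[(ii)] If $\alpha$ lies in a good fiber, then
$(K_Y+D+F)\cdot\alpha\leq-1$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\delta=-\pi^*E\cdot\alpha\geq0$. The two intersection numbers are
$$-a\,\delta+\sum_ja_j\,F_j\cdot\alpha\qquad\text{and}\qquad
-(a+1)\,\delta+\sum_jb_j\,F_j\cdot\alpha .$$
Under the respective hypotheses, no term is positive. If $\delta=0$, then
$\alpha$ is contracted by $\pi$. As $X$ is $\Q$-factorial, some
combination of the $F_j$ is $\pi$-ample \cite[Lemma 2.62]{KM}, so
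$F_j\cdot\alpha\neq0$ for some $j$. In either case, the intersection
numbers are negative. They are also integers.
\end{proof}

\subsubsection{The choice of $p$}

Fix a class $\beta'$ and nonnegative integers $m_{ij}$. Consider the
scheme parameterizing maps $h:\proj^1\rarr D$ of class $\beta'$ with
$h(\infty)\notin F$, together with distinct points
$t_1,\ldots,t_l\in\com$ satisfying
\begin{equation}\label{contact}
h^*(F_j)=\sum_{i=1}^lm_{ij}\,t_i\quad\text{for all $j$.}
\end{equation}
Constant maps are allowed. An irreducible component is {\em dominant} if
the points $h(\infty)$ are dense in $D$.

\begin{lm}\label{logdim}
A dominant component has dimension at most
$$n-1-(K_Y+D+F)\cdot\beta'+l .$$
\end{lm}

\begin{proof}
Let $\cT$ be the coherent sheaf on $\proj^1$ of local first order
deformations of $(h,t_1,\ldots,t_l)$ which preserve \eqref{contact}. The
deformations fixing the $t_i$ are the logarithmic vector fields along
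$h$. Every motion of $t_i$ is realized locally by reparameterization. We
obtain an exact sequence,
$$0\rarr h^*T_D(-\log F)\rarr\cT\rarr\bigoplus_{i=1}^l\com_{t_i}\rarr0 .$$
At a general point of a dominant component, generic smoothness shows
$H^0(\cT)$ surjects onto the fiber of $\cT$ at $\infty$. A generically
generated coherent sheaf on $\proj^1$ has vanishing $H^1$. Hence the
tangent space $H^0(\cT)$ has dimension $\chi(\cT)$, which is the stated
number.
\end{proof}

There are finitely many components with $A\cdot\beta'\leq b$ and
$l\leq b$. We choose a general point $p\in D$ and a small polydisc $V$
with the following properties:
\begin{enumerate}
\item[(a)] a free curve in $D$ of class $\beta$ passes through $p$,
\item[(b)] $V$ is disjoint from $F$ and from the pull-back $H$ of an
effective ample divisor on $X'$,
\item[(c)] every point of $D\cap V$ lies in a good fiber,
\item[(d)] any of the above components containing a map with
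$h(\infty)\in V$ is dominant.
\end{enumerate}
Construct $\cM$ with $M\geq\max(2b,d)$.

\subsubsection{The virtual class}

\begin{lm}\label{honest}
The class $\Phi_*[\cM]^{vir}$ is represented in $\Phi(\cM)$ by an
effective cycle $Z$. The support of $Z$ is the union of the
$v$-dimensional components of $\Phi(\overline{\cN})$, where
$\overline{\cN}$ is the closure of $\cN$ in $\cM$.
\end{lm}

\begin{proof}
Consider a point of $\cM\setminus\cN$. Let $\alpha=\beta-\beta'$ be the
sum of the vertical trees. Since $H\cdot\beta=0$ and $F_j\cdot\beta=0$,
property (b) and inequality \eqref{pos} imply
$$H\cdot\alpha\leq0,\qquad F_j\cdot\alpha\leq0 .$$
So the trees are contracted by $\phi\circ\pi$ and lie in $R=D\cup F$. By
Lemma~\ref{disc}(i),
$$-K_Y\cdot\beta'=c+K_Y\cdot\alpha\leq c-1 .$$
By Lemma \ref{count}, the analytic set $\Phi(\cM\setminus\cN)$ has
dimension less than $v$, and $\Phi(\cM)$ has dimension at most $v$.

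Hence $\Phi_*[\cM]^{vir}$ is a combination of the $v$-dimensional
components of $\Phi(\cM)$. The fiber of $\Phi$ over a general point of
such a component lies in $\cN$, where the virtual class is the
fundamental class. The coefficient is then a positive degree.
\end{proof}

We must intersect $Z$ with $\{u=0\}$. Divide the coordinates of $U$ into
two groups,
$$u''=(u_{1,1},\ldots,u_{1,d-1})$$
and the remaining $nM-d+1$ coordinates $u'$. All the excess is accounted
for by $u''$.

\begin{lm}\label{proper}
The set $\Phi(\overline{\cN})\cap\{u'=0\}$ is contained in $\{u=0\}$ and
has dimension at most $n-1+c+d$.
\end{lm}

\begin{proof}
Consider a point of $\overline{\cN}$ with $u'=0$, and let $(f,g)$ be its
section. We first show $f$ has image in $D$.

If not, there is a circle $|t|=\rho$ with $2<\rho<3$ on which
$x_1\circ f$ does not vanish. Let $w$ be the winding number of
$x_1\circ f$ on the circle. The nearby sections in $\cN$ have the same
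winding number. For these sections, the disc $|t|\leq\rho$ meets $D$ in
$D\cdot\beta+w$ points counted with multiplicity. Hence $w\geq d$. On the
other hand, since $u'=0$, the relation $x\circ f=u+g$ extends
$x_1\circ f$ holomorphically to $|t|\geq\rho$ with a pole of order at
most $d-1$ at $\infty$. By the argument principle, $w\leq d-1$, a
contradiction.

So $x_1\circ f$ vanishes on the annulus, and $u''=0$. The section is then
a map $h:\proj^1\rarr D$ with $h(\infty)\in V$. The whole stable map is
connected and contracted by $\phi\circ\pi$. By (c), it lies in a good
fiber.

The sections in $\cN$ are disjoint from $F$ by \eqref{pos}. Let $t_0$ be
any point of the unit disc, and choose a small disc about $t_0$ on whose
boundary $h$ avoids $F$. The degree of $\oh(F_j)$ on the part of the
domain over the small disc, relative to the canonical section on the
boundary, is constant under small deformations. The degree is therefore
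0. We conclude $h$ meets $F$ only at the points $t_1,\ldots,t_l$ where
the trees are attached, and
$$F_j\cdot\beta_i=-\,\mathrm{ord}_{t_i}\,h^*(F_j)\leq0 .$$

Lemma \ref{disc}(ii) now applies to {\em each} tree separately. Summing
over the trees, we obtain
\begin{eqnarray*}
-(K_Y+D+F)\cdot\beta'&=&c+d+\sum_{i=1}^l(K_Y+D+F)\cdot\beta_i\\
&\leq&c+d-l .
\end{eqnarray*}
By (d) and Lemma \ref{logdim}, the data $(h,t_1,\ldots,t_l)$ vary in
finitely many families of dimension at most $n-1+c+d$. These data and the
integers $A\cdot\beta_i$ determine the value of $\Phi$.
\end{proof}

\subsubsection{Positivity}

Since
$$v-(nM-d+1)=n-1+c+d,$$
Lemma \ref{proper} shows $Z$ meets the linear space $\{u'=0\}$ properly.
The intersection is an effective, invariant cycle $C$ in
$D^\circ\times L^\circ$ whose support is the full set-theoretic
intersection. The coordinates $u''$ vanish on $C$, so intersection with
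$\{u''=0\}$ is multiplication by their weights. By Lemmas \ref{local} and
\ref{honest},
\begin{equation}\label{final}
m\ \frac{e(L)}{z^{c+1}}\ [D^\circ\times L^\circ]
=(-1)^{d-1}(d-1)!\ z^{d-1}\,[C].
\end{equation}

The weights of $L$ are positive. So each component of $C$ is preserved by
the contraction of $L^\circ$ to the origin, and its projection to
$D^\circ$ is its intersection with $D^\circ\times0$, a closed analytic
set. We calculate the class of the component by restriction to the fiber
$L^\circ$ over a general point of $D^\circ$. If the projection is not
surjective, the class is 0. Otherwise, the fiber is a nonempty weighted
cone, and the class is a positive multiple of
$z^{\dim L-c-d}\,[D^\circ\times L^\circ]$.

Finally, we show some component of $C$ surjects onto $D^\circ$. By (a),
there is a free map $h:\proj^1\rarr D$ of class $\beta$ with
$h(\infty)=p$. As $\epsilon\rarr0$, the graph of $h(t/\epsilon)$
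converges to a point of $\Phi^{-1}(0)$. For small $\epsilon$, the graph
is thus a point of $\cN$. The map $\Phi$ is injective on
$\cN\cap\{u=0\}$, so the point is isolated in its fiber, and $\Phi$ is
finite on a neighborhood in $\cN$. The image of the neighborhood has pure
dimension $v$ and lies in the support of $Z$. The small deformations of
$h(t/\epsilon)$ in $D$ therefore give points of $C$. Since $h$ is free,
their projections cover an open set of $D^\circ$.

Hence $[C]$ is a positive multiple of
$z^{\dim L-c-d}\,[D^\circ\times L^\circ]$. As $e(L)$ is a positive
multiple of $z^{\dim L}$, equation \eqref{final} yields
$(-1)^{d-1}m>0$.
\qed

\section{Relative theory and birational maps}

\subsection{Inert classes}

Theorem \ref{nonvan} produces an invariant on a resolution of a step of
the sequence \eqref{mmp}. We must transport the result to $Y$.

For $\gamma\in H^{2n-2}(Y)$, let $I_\gamma$ be the span of the even
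classes $\alpha$ of positive degree satisfying $\alpha\cup\gamma=0$. We
call $\gamma$ {\em inert} if
$$\Big\langle\tau_k(\gamma)\prod_{i=1}^r\tau_{k_i}(\alpha_i)
\Big\rangle_\beta=0$$
for all $\beta$, $r$, $k$, $k_i$, and all $\alpha_i\in I_\gamma$. The
condition is automatic for $\beta=0$. Hence every class orthogonal to
$\bS(Y)$ is inert.

\subsection{The degeneration formula}\label{degen}

Let $\iota:Z\rarr Y$ be a connected, nonsingular subvariety of
codimension $e\geq1$ with normal bundle $N$. Let
$\sigma:\widetilde Y\rarr Y$ be the blow-up, with exceptional divisor
$B$. If $e=1$, then $\widetilde Y=Y$ and $B=Z$. We assume
$$\iota^*\gamma=0,$$
which is automatic if $e\geq2$.

A {\em part} is a pair $(\mu,\delta)$ of a contact order $\mu\geq1$ and
an even class $\delta\in H^*(B)$. We view parts as linear in $\delta$.
Consider the connected, genus 0, relative invariants
\begin{equation}\label{rel}
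\Big\langle\tau_k(\sigma^*\gamma)\prod_{i=1}^r
\tau_{k_i}(\sigma^*\alpha_i)\ \Big|\ \eta
\Big\rangle^{\widetilde Y/B}_{\widetilde\beta},\qquad
\alpha_i\in I_\gamma,
\end{equation}
where $\eta$ is a collection of parts.

\begin{lm}\label{absrel}
The class $\gamma$ is inert if and only if all the invariants \eqref{rel}
vanish.
\end{lm}

\begin{proof}
Degenerate $Y$ to $\widetilde Y\cup_BP$, where $P=\proj(N\oplus\oh_Z)$.
The degeneration formula \cite{Li} expresses a genus 0 invariant of $Y$
as a sum over trees with vertices labelled by $\widetilde Y$ and $P$.
Since $\gamma$ restricts to 0 on $P$, the vertex carrying $\gamma$ is
labelled by $\widetilde Y$. We call it the {\em root}. Each branch at the
root contributes a linear combination of parts. Only even classes occur
because all the insertions are even. The root contributes an invariant
\eqref{rel}, so the vanishing of \eqref{rel} implies $\gamma$ is inert.

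For the converse, we study the branches whose class in $Y$ is 0. A vertex
labelled by $\widetilde Y$ with class 0 in $Y$ has nonpositive
intersection with $B$ and cannot carry an edge. So such a branch is a
single vertex labelled by $P$, with one contact of order $\mu$ and class
$\mu$ times a line in a fiber of $P\rarr Z$.

If the branch has no markings, its virtual dimension exceeds $\dim B$ by
$e\mu-1$. It contributes only if $e=\mu=1$, and then contributes the part
$(1,1)$. We call $(1,1)$ {\em trivial} when $e=1$. When $e\geq2$, no part
is trivial.

For an even class $\alpha\in H^*(Z)$, we have
$\iota_*\alpha\in I_\gamma$. We specialize $\iota_*\alpha$ to the zero
section of $P$. Let $\Lambda(\tau_s(\iota_*\alpha))$ be the sum of the
contributions of the branches of class 0 in $Y$ which carry only the
insertion $\tau_s(\iota_*\alpha)$. Write
$$s=e(\mu-1)+j,\qquad0\leq j\leq e-1 .$$
The term of contact order $\mu'$ has weight of complex degree
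$s-e(\mu'-1)$. It vanishes for $\mu'>\mu$, and its weight lies in the
ideal generated by $H^{>0}(Z)$ for $\mu'<\mu$. Let $\mathsf h$ be the
hyperplane class on $B=\proj(N)$. By restriction to a fiber over $Z$,
$$\Lambda(\tau_s(\iota_*\alpha))=\lambda\cdot(\mu,\alpha\,\mathsf h^j)
+\cdots,$$
where the weights of the omitted terms involve classes on $Z$ of degree
greater than $\deg\alpha$. Up to a nonzero factor, $\lambda$ is the
invariant
$$\big\langle\tau_s(\mathrm{pt})\ \big|\ (\mu,\mathsf h^{e-1-j})
\big\rangle^{\proj^e/\proj^{e-1}}_{\mu},$$
which is nonzero by the calculation of \cite[Section 7]{HLR}. By
descending induction on $\deg\alpha$, every part equals
$\Lambda(\theta)$ for a finite linear combination $\theta$ of the
insertions $\tau_s(\iota_*\alpha)$.

Now let $\gamma$ be inert. Take the weights of parts in a homogeneous
basis containing 1. We prove the vanishing of \eqref{rel} by
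lexicographic induction on the degree of
$\beta=\sigma_*\widetilde\beta$, the number $r$, and the number $l$ of
nontrivial parts of $\eta$. Write the nontrivial parts as
$\Lambda(\theta_1),\ldots,\Lambda(\theta_l)$, and apply the degeneration
formula to
$$\Big\langle\tau_k(\gamma)\prod_{i=1}^r\tau_{k_i}(\alpha_i)
\prod_{j=1}^l\theta_j\Big\rangle_\beta=0 .$$
By induction, a term vanishes if a branch has nonzero class in $Y$ or
carries one of the $\alpha_i$. Of the remaining terms, those with two of
the $\theta_j$ on one branch have fewer than $l$ nontrivial parts and
also vanish. We are left with the terms in which each $\theta_j$ lies on
its own branch. If $e=1$, the number of trivial parts is determined by
$B\cdot\beta$. If $e\geq2$, the class of the root is determined by
$\beta$ and the total contact order. The sum of these terms is therefore
a nonzero multiple of \eqref{rel}.
\end{proof}

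\begin{lm}\label{blow}
Let $e\geq2$. The class $\gamma$ is inert on $Y$ if and only if
$\sigma^*\gamma$ is inert on $\widetilde Y$.
\end{lm}

\begin{proof}
Suppose $\sigma^*\gamma$ is inert. By Lemma \ref{absrel} for the divisor
$B\subset\widetilde Y$, the invariants \eqref{rel} vanish. By Lemma
\ref{absrel} for $Z\subset Y$, the class $\gamma$ is inert.

Suppose $\gamma$ is inert, so the invariants \eqref{rel} vanish. The
space $I_{\sigma^*\gamma}$ is spanned by $\sigma^*I_\gamma$ and the
classes pushed forward from $B$. Degenerate $\widetilde Y$ to the normal
cone of $B$, and specialize the latter classes to the new component. The
root of every tree then contributes an invariant \eqref{rel}. Hence
$\sigma^*\gamma$ is inert.
\end{proof}

\subsection{Proof of Theorem \ref{equal}}

By Theorem \ref{van}, we need only prove the following property of $Y$:
\begin{equation}\label{star}
\text{every inert class is orthogonal to $\bN(Y)$.}
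\end{equation}
We will use the weak factorization theorem \cite{AKMW}. A birational map
of nonsingular, projective varieties which is an isomorphism on an open
set $O$ is a composition of blow-ups and blow-downs of nonsingular,
projective varieties, with connected, nonsingular centers disjoint from
$O$.

We first show \eqref{star} is a birational property. Let
$\sigma:\widetilde Y\rarr Y$ be a blow-up with $e\geq2$. Then
$$\bN(\widetilde Y)=\sigma^*\bN(Y)+\Q\cdot B .$$
By Lemma \ref{blow}, property \eqref{star} for $\widetilde Y$ implies
\eqref{star} for $Y$. Conversely, an inert class on $\widetilde Y$ is
orthogonal to $B$ by Theorem \ref{nonvan} applied to $\sigma$. A curve
class orthogonal to $B$ is the pull-back of its push-forward. By Lemma
\ref{blow} again, \eqref{star} for $Y$ implies \eqref{star} for
$\widetilde Y$.

We may therefore assume $Y$ itself admits a sequence \eqref{mmp} with plt
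divisorial contractions. Let $E_1,E_2,\ldots$ be the negative divisors of
$Y$ in the order of their contraction. Let $\gamma$ be inert. We prove
$\gamma\cdot E_i=0$ by induction on $i$.

Let $\phi:X\rarr X'$ be the step which contracts $E_i$. Let
$\pi:Y'\rarr X$ be a resolution as in Theorem \ref{nonvan}, with divisors
$D$ and $F_j$. There is an open set $O\subset X$, with complement of
codimension at least 2, over which both $Y$ and $Y'$ are isomorphic to
$X$. The prime divisors in $Y\setminus O$ are $E_1,\ldots,E_{i-1}$. The
prime divisors in $Y'\setminus O$ are the $F_j$.

Factor the map $Y\dashrightarrow Y'$ away from $O$, and transport
$\gamma$ by pull-back and push-forward. By the inductive hypothesis,
$\gamma$ is orthogonal to every divisor in the complement of $O$. The
property is preserved by a blow-up. At a blow-down, the class is
orthogonal to the exceptional divisor and is thus a pull-back, so the
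property is again preserved. At each step, the intersection with the
strict transform of $E_i$ is unchanged, and the class remains inert by
Lemma \ref{blow}. We obtain an inert class $\gamma'$ on $Y'$ satisfying
$$\gamma'\cdot F_j=0,\qquad\gamma'\cdot D=\gamma\cdot E_i .$$
By Theorem \ref{nonvan},
$$0=\big\langle\tau_{c-1}(\gamma')\big\rangle_\beta
=m\ \gamma\cdot E_i$$
with $m\neq0$. The induction is complete.
\qed

\subsection{Proof of Corollary \ref{kod}}

Uniruledness is a symplectic deformation invariant of nonsingular,
projective varieties \cite{Kol,Ruan2}, so $Y_2$ is not uniruled. By
Theorems \ref{van} and \ref{equal},
$$\bN(Y_1)=\bS(Y_1)=\bS(Y_2)\subset\bN(Y_2),$$
and (i) follows.

For (ii), we show a non-uniruled variety $Y$ is birational to a
projective, terminal variety $X$ with numerically trivial canonical class
if and only if
$$K_Y\in\bN(Y).$$
If $X$ exists, the canonical class of a common resolution of $X$ and $Y$
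is numerically an effective divisor exceptional over $X$. Such a divisor
is equal to its own negative part \cite[Chapter III]{Nak}. Pushing forward
to $Y$, we find $K_Y\in\bN(Y)$. Conversely, if $K_Y\in\bN(Y)$, the last
term $X_N$ of \eqref{mmp} has numerically trivial canonical class.

By (i), the condition passes from $Y_1$ to $Y_2$. The numerically trivial
canonical class of a projective, terminal variety is torsion \cite{Kaw}.
Hence $Y_2$ has Kodaira dimension 0.
\qed

\subsection{Contractions which are not plt}\label{last}

The plt hypothesis was used twice: to find free curves away from the
singularities and to prove Lemma \ref{disc}(ii). Lemma \ref{honest}
requires only that $X$ be terminal. If some $b_j$ is not positive, the
bound of Lemma \ref{proper} can fail. The excess components then
contribute to \eqref{final} with both signs, and we do not know how to
exclude cancellation. Conjecture 1 remains open for such contractions.

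\end{document}
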